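\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{definition}[lem]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\capt}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Es}{Es}
\numberwithin{equation}{section}

\title{Steady random flows in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a passive tracer in a time-independent, mean-zero, incompressible random velocity field on $\RR^d$, without molecular diffusion. We consider a class of smooth fields with finite range of dependence, which includes Gaussian fields. In all sufficiently high dimensions we prove that the streamline of the tracer is unbounded with positive probability, and that on this event it scales to a non-degenerate Brownian motion. No parameter of the field is assumed to be small.

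The proof rests on a lower bound for the flux that escapes from an arbitrary set. We obtain it by shifting the Gaussian stream tensor separately along each streamline.
\end{abstract}

\maketitle

\section{Introduction}

A passive tracer in a steady flow is a solution of
\[
\dot X(t)=u(X(t)),
\]
where $u$ is a random divergence-free vector field on $\RR^d$. Once the field is sampled the motion is deterministic, and whenever the tracer comes back to a region it finds the same eddies there. The turbulent diffusion problem, which goes back to Taylor \cite{Ta} and was formulated in this setting by Kesten and Papanicolaou \cite{KP}, asks when $X$ nevertheless behaves like Brownian motion. The case of a time-independent field of mean zero has remained largely open, see the introduction of \cite{KR}.

We solve this problem in high dimensions for a class of fields that we call \emph{admissible}. Space is divided into unit cubes. The fluxes through their faces are the discrete curl of independent Gaussian variables, and inside each cube the fluid is stirred by independent eddies. The exact definition is in \S\ref{sec:prelim}. In Appendix~\ref{app} we construct an admissible field which is centered Gaussian and $C^\infty$, has finite range of dependence, and is invariant in law under all symmetries of $\ZZ^d$.

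\begin{thm}\label{thm:1}
There is an absolute constant $d_0$ such that the following holds. Let $d\ge d_0$, let $u$ be an admissible field on $\RR^d$, and let $X(0)$ be uniform in $[-\frac12,\frac12]^d$ and independent of $u$. Then $X$ is unbounded with positive probability. Conditioned on this event, $|X(t)|\to\infty$ almost surely, and there is a constant $\sigma\in(0,\infty)$ such that
\[
\Big\{\frac{X(st)}{\sqrt t}\Big\}_{s\ge0}\to\{\sigma B(s)\}_{s\ge0}\qquad\text{as }t\to\infty.
\]
Here $B$ is a standard Brownian motion in $\RR^d$, and the convergence is in law for the locally uniform topology.
\end{thm}

Our value of $d_0$ is enormous and we made no effort to reduce it. The physical dimension $d=3$ remains open, and so do fields with no cell structure, such as isotropic Gaussian fields.

\subsection{The turbulent diffusion problem}
In the plane, streamlines are level lines of a stream function. For stream functions with short-range correlations these are typically bounded \cite{AM}, and the tracer does not diffuse. From dimension three on there is no such conserved quantity, and Kraichnan's simulations of frozen Gaussian fields \cite{Kr} suggest that it does.

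Even so, a smooth field may have invariant tori. They trap a positive volume of fluid, so the conditioning in Theorem~\ref{thm:1} is needed. They can also hold an unbounded streamline for a very long time. We therefore use the number of cubes discovered by the tracer as a clock, and return to real time only at the end.

\subsection{Previous work}
The known theorems rely on a mechanism that forces the tracer to see new randomness. One such mechanism is molecular diffusion. For this see Avellaneda and Majda \cite{AvM}, Fannjiang and Papanicolaou \cite{FP} and, on the lattice, Kozma and T\'oth \cite{KT}. A second is decorrelation in time, used by Komorowski and Papanicolaou \cite{KoP} and by Fannjiang and Komorowski \cite{FK}. A third is a mean flow that dominates the fluctuations, as in Kesten and Papanicolaou \cite{KP} and Komorowski and Ryzhik \cite{KR}. We know of no earlier result, in any dimension, for a centered Gaussian field with short-range correlations and none of these mechanisms.

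More is known about discrete relatives of the problem. Elboim and Sly \cite{ES} proved that the interchange process at large times has infinite, diffusive cycles when $d\ge5$, and Klippel \cite{Kl} recently obtained infinite cycles for $d\ge3$. Elboim, Gloria and Hern\'andez \cite{EGH} proved diffusivity over long time scales for the dilute mirror model. Elboim and Kozma \cite{EK} proved that weakly once-reinforced random walk is diffusive when $d\ge6$. Each of these models has a parameter that makes it close to a random walk.

\subsection{The method of proof}
We start with a capacity estimate (\S\ref{sec:cap}). Project onto the first $20$ coordinates, and let $A$ be a finite set in the projection. If fluid were injected above $A$, incompressibility would force streamlines to escape from it. A field with sources is singular with respect to ours. A single streamline, however, meets few of the layers parallel to the projection, and along it the injected flow can be imitated by a small change of the stream tensor. So streamlines escape from $A$ in the true field as well.

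We apply this with $A$ the projected past of the tracer. It follows that, with polynomially small probability, the projection has many cut points. At each of them we may change a step in one of the remaining $d-20$ directions without creating an intersection. In \S\ref{sec:bridges} this gives families of paths of length at most $t$ that have probability at least $t^{-12}$, and whose endpoint is spread over $t^{d/2000}$ sites. Only the second exponent grows with $d$.

From these paths we build \emph{links} (\S\ref{sec:links}). After a link, the tracer is very unlikely to hit its earlier past unless it first hits the link. A last exit argument shows that links are created often. The main danger is that the tracer creeps back along its own trace and destroys them one by one. We show that it cannot pass the middle of a link backwards without a fair chance of escaping for good. Hence links that survive are frequent. They serve as approximate regeneration times (\S\ref{sec:concat}), and the theorem follows.

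\subsection{Comparison with \texorpdfstring{\cite{ES,EK}}{earlier arguments}}
Two ingredients are due to Elboim and Kozma \cite{EK}. One is to compare the capacity of the trace with the sum of the conditional escape probabilities along it. The other is to bound such a sum from below by a last exit decomposition. The passage from approximate concatenation to Brownian motion follows \cite{ES,EK}. Those papers use an induction on scales whose base is a simple random walk. We have no such base, and Proposition~\ref{prop:cap} takes the place of the induction.

Cut points of a projection were used by Bolthausen, Sznitman and Zeitouni \cite{BSZ}, in a model where the projection is a random walk by assumption. We also use Nummelin's splitting \cite{Nu} and the bridge decomposition of Hammersley and Welsh \cite{HW}.

\subsection{Preliminaries}\label{sec:prelim}
We identify $x\in\ZZ^d$ with the unit cube centered at $x$ and call it a \emph{cell}. An edge of $\ZZ^d$ is identified with the face between its two cells. Distances are in the supremum norm, and $B(x,\rho)$ is the box of radius $\rho$ around $x$. The \emph{height} of a cell is its first coordinate.

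A \emph{plaquette} is a $4$-cycle of $\ZZ^d$, given an arbitrary orientation. It \emph{touches} a set if one of its vertices is in the set. Note that no plaquette touches two sets which are at distance at least $2$. Let $(\xi_p)$ be independent standard Gaussians indexed by plaquettes. The flux through a directed edge $e$ is
\[
F(e)=\sum_{p\ni e}\pm\xi_p,
\]
with the plus sign when the orientations of $e$ and $p$ agree. The vector $F_x=(F(x,x+n))_n$ of fluxes out of $x$, indexed by the $2d$ unit vectors $n$, has sum zero.

Let $(\omega_x)_{x\in\ZZ^d}$ be i.i.d.\ and independent of $\xi$. A field is \emph{admissible} if
\[
u(x+z)=U(z;F_x,\omega_x),\qquad x\in\ZZ^d,\ z\in[-\tfrac12,\tfrac12]^d,
\]
where the measurable function $U$ satisfies the following for all vectors $f$ with sum zero.
\begin{itemize}
\item[(A1)] \emph{Incompressibility.} The field $U(\cdot\,;f,\omega)$ is smooth and divergence-free. Near the face with outer normal $n$ it equals $f_n\,g\,n$. Here $g$ is a fixed probability density in the coordinates along the face, which is smooth, has the symmetries of the face, and vanishes near its boundary.
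\item[(A2)] \emph{Symmetry.} Applying a symmetry of the cube to $U(\cdot\,;f,\omega_0)$ has the same effect in law as applying it to $f$.
\item[(A3)] \emph{Stirring.} There is $C_0$ with the following property. Let $M\ge1$, $|f|\le M$, $f_n\le-e^{-M^2}$ and $f_{n'}\ge e^{-M^2}$. Then for $g$-almost every entry point on the face $n$, the law of the exit point under $U(\cdot\,;f,\omega_0)$ is at least $e^{-C_0M^2}g$ on the face $n'$.
\end{itemize}

Throughout, $d$ is large, $k:=20$ and $m:=d-k$. We write $\bar x\in\ZZ^k$ for the first $k$ coordinates of $x$. The constants $C,c>0$ may depend on $d$ and on the field. In contrast, \emph{the constants implicit in exponents $O(1)$ and $O(1/d)$ are absolute}, and $d_0$ is chosen in terms of them. The scales $n,t,N,R$ are always sufficiently large, and we ignore integer parts.

\section{Cutting and gluing}

\subsection{The stationary tracer}
Since $u$ preserves volume, almost every streamline that enters a cell leaves it, and the map from entry points to exit points preserves the flux measure $|F|g$.

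Choose the environment and a neighbour $y$ of the origin with joint weight proportional to $F(y,0)^+$. Start the tracer on the face $(y,0)$, at a point with density $g$. Call this law $Q$, and let $(Y_s)_{s\in\ZZ}$ be the successive cells of the tracer, with $Y_0=0$. Until \S\ref{sec:proof}, time means the index $s$.

Let $W$ be the sum of all $\ZZ^d$-translates of $Q$. By conservation of flux, $W$ is invariant under the time shift. So for every time $s$, directed edge $e$ and event $E$,
\begin{equation}\label{eq:palm}
W\big((Y_{s-1},Y_s)=e,\ E\big)=c_d\,\EE\Big[F(e)^+\int \mathbf 1_E\,g(z)\,dz\Big],
\end{equation}
where $z$ is the point at which $e$ is crossed.

\subsection{Marks and cut times}
A cell $x$ is \emph{open} if $|\xi_p|\le1$ for all plaquettes touching it, and both $F(x-e_1,x)$ and $F(x,x+e_1)$ are at least $\frac12$. Fix such fluxes and an entry point on the lower face. By (A3), the law of the exit point dominates $c_0g$ on the upper face, for some $c_0>0$.

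Whenever the tracer passes through an open cell from the lower face to the upper one, we \emph{mark} the passage by an independent coin. The success probability is the Radon--Nikodym derivative of $c_0g$ with respect to this law, evaluated at the exit point. Thus, after averaging over $\omega_x$, the passage is marked with probability $c_0$, and then the exit point has density $g$. Let
\[
P:=Q(\,\cdot\mid\text{the passage at time $0$ is marked}).
\]

A \emph{path} is a finite nearest-neighbour sequence of cells in which some positions are marked. Marks that are not specified are summed over. We use $Y[s,s']$ both for the path and for its set of cells. We write $W(\gamma)$ for the measure of the event that $Y$ follows $\gamma$ from time $0$. We use $Q(\gamma)$ and $P(\gamma)$ in the same way, after translating $\gamma$ to start at the origin.

An event is \emph{attached} to $\gamma$ if, when the tracer follows $\gamma$, it is determined by the plaquettes touching $\gamma$, the variables $\omega_x$ for $x\in\gamma$, and the motion and coins in these passages. Let $\cF_s$ be generated by $Y[0,s)$ and the events attached to it. Note that $Y_s$ is $\cF_s$-measurable.

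A \emph{cut time} of a path is a marked time such that the cells strictly before it are at distance at least $2$ from the cells strictly after it. If $\gamma$ ends with a mark and $\gamma'$ begins with one, let $\gamma\circ\gamma'$ be the path obtained by identifying these two passages.

\begin{lem}[Cutting]\label{lem:cut}
If the junction is a cut time of $\gamma\circ\gamma'$, then $W(\gamma\circ\gamma')=W(\gamma)P(\gamma')$. This remains true if we add events attached to the parts strictly before and strictly after the junction.
\end{lem}

\begin{proof}
Let $x$ be the junction. We may assume that both parts are non-empty, so that they contain $x-e_1$ and $x+e_1$ respectively. Neither part then visits a cell within distance $1$ of $x$ at the height of $x$.

Apply \eqref{eq:palm} to the edge $(x-e_1,x)$ and average over $\omega_x$ and the coin. The exit point becomes independent of everything else. The rest of the integrand is a product of three factors. They depend on the plaquettes touching the first part, on those touching the second part, and on the plaquettes at $x$ orthogonal to $e_1$. Indeed, openness of $x$ is a separate condition on each of these disjoint sets. Hence $W(\gamma\circ\gamma')=a(\gamma)a'(\gamma')$ for some functions $a,a'$. The same formula holds when one or both parts are deleted, and the lemma follows.
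\end{proof}

\subsection{Routes}
Let $\gamma$ and $\eta$ be paths at distance at least $2$. A \emph{route} from $\gamma$ to $\eta$ is a path $\pi$ disjoint from both, with first cell $y$ and last cell $z$, such that the sequence $\gamma\pi\eta$ is a path and:
\begin{enumerate}
\item $\pi$ is self-avoiding, and only consecutive cells of $\pi$ are neighbours;
\item the cells of $\pi$ within distance $1$ of $\gamma$ are within distance $3$ of $y$, and those within distance $1$ of $\eta$ are within distance $3$ of $z$;
\item every edge of $\pi$ lies in three plaquettes that touch neither $\gamma$ nor $\eta$.
\end{enumerate}

Here is the basic example. Suppose that $\gamma$ and $\eta$ avoid a box of radius $\rho\ge10$, that $y$ and $z$ are on its boundary, and that $\dist(y,\eta)$ and $\dist(z,\gamma)$ exceed $5$. Consider the cells of the box that are interior or within distance $3$ of $y$ or $z$. A shortest path from $y$ to $z$ through these cells is a route of length at most $C\rho$, because each edge of a box lies in $d-1$ of its plaquettes. The same works if $\gamma$ meets the box exactly in its axis parallel to $e_1$. We then delete the axis, and also its $1$-neighbourhood except within distance $3$ of $y$.

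Let $M\ge1$. A cell is \emph{good} if all plaquettes within distance $5$ of it have $|\xi_p|\le M$, and all its edges have $|F|\ge e^{-M^2}$. Let $G_\gamma$ be the event that the tracer steps from $\gamma$ to $y$ through an edge of flux at least $e^{-M^2}$, and that $|\xi_p|\le M$ for the plaquettes touching $\gamma$ within distance $5$ of $y$. It is attached to $\gamma$, and it holds if the step is to $y$ and $y$ is good. Define $G_\eta$ in the same way, using the step from $z$ to $\eta$.

\begin{lem}[Gluing]\label{lem:glue}
For a route $\pi$ and events $E,E'$ attached to $\gamma,\eta$ respectively,
\[
W(\gamma\pi\eta;\,E\cap E')\ge e^{-C(|\pi|+M^2)}\,W(\gamma;E\cap G_\gamma)\,W(\eta;E'\cap G_\eta).
\]
We may also require marks at any cells that $\pi$ crosses straight in direction $e_1$, at distance more than $5$ from $y$ and $z$.
\end{lem}

\begin{proof}
By (1), a plaquette contains two edges of $\pi$ only if they are consecutive. So by (3), each edge $e$ of $\pi$ has a private plaquette, which contains no other edge of $\pi$ and touches neither $\gamma$ nor $\eta$.

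If no plaquette of $e$ touches $\gamma\cup\eta$, require the private one to contribute an amount in $[\frac34,1]$ to $F(e)$. Otherwise require a contribution in $[3dM,3dM+1]$. By (2), the second case occurs for at most $C$ edges. Require also that $|\xi_p|\le1/(10d)$ for all other plaquettes touching $\pi$ but not $\gamma\cup\eta$. These requirements have probability at least $e^{-C(|\pi|+M^2)}$.

When they hold together with $G_\gamma$ and $G_\eta$, the flux along every edge of $\pi$ is at least $\frac12$, and the cells to be marked are open. The fluxes at the cells of $\pi$ are bounded by $C$, except at $C$ cells where they are bounded by $CM$. Use \eqref{eq:palm} at the edge into $y$, and apply (A3) in each cell of $\pi$. The tracer follows $\pi$ and enters $\eta$ with density at least $e^{-C(|\pi|+M^2)}g$. Finally, use \eqref{eq:palm} at the edge into $\eta$, whose flux is at most $2dM$.
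\end{proof}

\subsection{Choosing good cells}
Given a scale $N$, put
\begin{equation}\label{eq:LMr}
L:=(\log N)^{\frac1{100d}},\qquad M^2:=(\log N)^{1-\frac1{200d}},\qquad r:=(\log N)^{1/4}.
\end{equation}
A quantity is \emph{negligible} if it decays faster than every power of $N$. Let $\PP$ stand for either $Q$ or $P$. For a route of length at most $Cr$, Lemma~\ref{lem:glue} gives
\begin{equation}\label{eq:cond}
\PP(Y\text{ continues with }\pi\eta\mid\cF_s)\ge N^{-o(1)}\,W(z\eta;\ z\text{ is good})
\end{equation}
on the event that $Y[0,s)=\gamma$, $Y_s=y$ and $y$ is good.

Call $w$ \emph{tame} if fewer than $L/3$ cells of $B(w,3r)$ are not good. A cell fails to be good with probability at most $Ce^{-M^2/2}$, and these events have finite range of dependence. So $w$ fails to be tame with probability at most $(Cr^de^{-M^2/2})^{cL}$, which is negligible. The same holds under $Q$ and $P$, where the environment has a square integrable density.

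Suppose that $w$ is tame, that $\rho_0+L\le3r$, and that a path crosses the annulus of radii $\rho_0$ and $\rho_0+L$ around $w$ inwards. Then for more than two thirds of the radii $\rho\in[\rho_0,\rho_0+L)$, its first cell in $B(w,\rho)$ is good, since these cells are distinct. The same holds for the last cells of a path going outwards.

\section{The capacity estimate}\label{sec:cap}

\subsection{Escaping from a set}
Fix $R$ and let $T:=R^{40}$. Let $\theta$ be the first positive time at which $|\bar Y|>R$. For $A\subseteq B(0,R/2)\subset\ZZ^k$ and $a\in A$, define
\[
\Es(a):=W\big(Y_0=(a,0),\ \theta\le T,\ \bar Y[1,\theta]\cap A=\emptyset\big),\qquad \capt_R(A):=\sum_{a\in A}\Es(a).
\]

\begin{prop}\label{prop:cap}
We have $\capt_R(A)\ge c\,|A|^{4/5}R^{-160/m}$.
\end{prop}

\begin{proof}
Let $D:=B(0,R)\setminus A$. Let $v:\ZZ^k\to[0,1]$ be $1$ on $A$, harmonic on $D$ and $0$ elsewhere, and let $\mathcal C$ be its Dirichlet energy. This energy is at least a constant times the random walk capacity of $A$ (see \cite[\S6.5]{LL}), and so $\mathcal C\ge c|A|^{1-2/k}$. Put
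\[
h(z,z'):=\lambda\,(v(z)-v(z')),\qquad\lambda:=c_1T^{-2/m},
\]
with $c_1$ small, and copy this flow to every layer $\ZZ^k\times\{y\}$. Let $H(z):=\sum_{z'\sim z}h(z,z')^2$, so that $\sum_zH(z)=2\lambda^2\mathcal C$.

We first show that streamlines escape when $F$ is replaced by $F+h$. These fluxes sum to zero at each cell of $D\times\ZZ^m$, so $U$ defines an incompressible field there. Follow the streamlines that enter from $A\times\{0\}$ until they leave $D\times\ZZ^m$. Let $w_\gamma(F+h)$ be the flux of those that follow the path $\gamma$, and let $\mu_h(\gamma):=\EE\,w_\gamma(F+h)$. Streamlines do not merge, and the law is invariant under translations in $\ZZ^m$. Therefore, for $z\in D$,
\begin{equation}\label{eq:visits}
\sum_\gamma\mu_h(\gamma)\,\#\{i:\bar\gamma_i=z\}\le\EE\big[\text{inflow into the cell }(z,0)\big]\le C.
\end{equation}
The same bound shows that almost every streamline leaves $D\times\ZZ^m$. Likewise, the mass of the paths that end in $A\times\ZZ^m$ is at most the expected inflow into $A\times\{0\}$ from $D\times\{0\}$. The expected outflow is larger than this by $\lambda\mathcal C$. Hence the paths that leave $B(0,R)\times\ZZ^m$ have mass at least $\lambda\mathcal C$.

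Let $\Gamma$ be the set of those among them that have at most $T$ steps and satisfy $\sum H(\bar\gamma_i)\le C\lambda$, the sum being over the cells above $D$. By \eqref{eq:visits} and Markov's inequality,
\begin{equation}\label{eq:tilted}
\mu_h(\Gamma)\ge\lambda\mathcal C/2.
\end{equation}

Next we imitate $h$ along a given $\gamma\in\Gamma$. Let $V\subset\ZZ^m$ be the set of layers met by its cells above $D$, so $|V|\le T$. Every $V'\subseteq V$ has at least $|V'|^{1-1/m}\ge T^{-1/m}|V'|$ boundary edges. By the max-flow min-cut theorem there is a flow $j$ on $\ZZ^m$ with divergence $1$ on $V$ and $|j|\le T^{1/m}$. To the oriented plaquette
\[
(z,y)\to(z',y)\to(z',y')\to(z,y')
\]
assign the value $\psi=h(z,z')j(y,y')$, and assign $0$ to plaquettes of other types. The resulting flux along $((z,y),(z',y))$ is $h(z,z')\operatorname{div}j(y)$. Along $((z,y),(z,y'))$ it is $-j(y,y')\operatorname{div}h(z)$. So it equals $h$ on all edges at the cells of $\gamma$ above $D$. We keep $\psi$ only on the plaquettes touching these cells. Then $\|\psi\|_2^2\le CT^{2/m}\lambda\le1$ if $c_1$ is small.

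The function $w_\gamma$ sees only the fluxes at these cells. So adding $h$ to $F$ has the same effect on it as adding $\psi$ to $\xi$. By the Gaussian shift formula and Cauchy--Schwarz,
\[
\mu_h(\gamma)^2=\EE\big[w_\gamma(F)e^{\langle\psi,\xi\rangle-\|\psi\|_2^2/2}\big]^2\le e^{\|\psi\|_2^2}\mu_0(\gamma)\mu_{2h}(\gamma).
\]
Take square roots, sum over $\Gamma$ and use Cauchy--Schwarz again. The total mass of $\mu_{2h}$ is at most $C|A|$, so \eqref{eq:tilted} gives
\[
\mu_0(\Gamma)\ge c\lambda^2\mathcal C^2/|A|\ge cT^{-4/m}|A|^{1-4/k}.
\]
By \eqref{eq:palm}, $\capt_R(A)\ge c_d\,\mu_0(\Gamma)$.
\end{proof}

Taking $A=\{0\}$, we get
\begin{equation}\label{eq:reach}
Q(\theta\le R^{40})\ge cR^{-1/100}.
\end{equation}

\subsection{Switches}
A path has a \emph{switch} at time $s$ if $s$ and $s+3$ are interior cut times of its projection to $\ZZ^k$, and the three steps between them are $e_1,v,e_1$ with $v\in\{\pm e_i:i>k\}$. The next lemma converts capacity into switches.

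Take $N=R$ in \eqref{eq:LMr}, and fix a set $K\subset\ZZ^k$, possibly empty. Let $E_s$ be the event that $s\le\theta\le s+2T$, that $\dist(\bar Y[s,\theta],K)\ge2$, and that $Y[0,\theta]$ has a switch at some time in $[s,s+r]$.

\begin{lem}\label{lem:switch}
Outside an event of negligible $\PP$-probability, the following holds. Let $\tau\le T$, and suppose that the $10L$-neighbourhood $A$ of $\bar Y[0,\tau]\cup K$ lies in $B(0,R/2)$. Then
\[
\sum_{s=1}^\tau\PP(E_s\mid\cF_s)\ge R^{-o(1)}\big(\capt_R(A)-C(|K|+1)L^k\big).
\]
\end{lem}

\begin{proof}
Assume that all of $B(0,T)$ is tame. Discard the points of $A$ within distance $20L$ of $K\cup\{0\}$. Let $a$ be a remaining point with $\Es(a)>0$. It has a neighbour outside $A$, so $\dist(a,\bar Y[0,\tau])=10L$. Choose $w\in Y[0,\tau]$ with $|\bar w-a|=10L$, and let $x$ be the cell above $a$ in the layer of $w$. Choose $\rho\in[L,2L)$ such that the first cell $Y_s$ of the tracer in $B(w,\rho)$ is good.

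Now consider the trajectories counted by $\Es(a)$, translated to start at $x$, each with its own environment. Apart from a negligible measure, their last cell in $B(x,\rho')$ before $\theta$ is good for some $\rho'\in[L,2L)$. At the cost of a factor $R^{-o(1)}$ we may fix $\rho'$ and this cell $z$. Let $\eta$ be the path after this visit, up to time $\theta$. Shifting time to the visit is injective, because the original time $0$ is the latest earlier visit to $A\times\ZZ^m$. Hence, up to a negligible error,
\[
\sum_\eta W(z\eta;\ z\text{ is good})\ge R^{-o(1)}\Es(a).
\]

The past $Y[0,s)$ avoids $B(w,\rho)$, and its projection is at distance at least $10L$ from $a$. Each $\eta$ avoids $B(x,\rho')$, and its projection is at distance more than $10L$ from $\bar Y[0,\tau]$. So the segment $[w,x]$ is at distance at least $L/2$ from both.

Take a route from $Y_s$ to $z$ of length at most $CL$ that runs through the interiors of the two boxes, and otherwise within distance $C$ of this segment. Near the midpoint let it make the steps $e_1,e_1,e_d,e_1,e_1$. Since $k\ge3$, a detour of bounded length turns the middle three of these steps into a switch of the route, once the two marks are imposed. The first half of the route is within $5L+C$ of $w$ and the second half is within $5L+C$ of $x$. So this is also a switch of the whole glued path. The route and $\eta$ stay away from $K$.

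By \eqref{eq:cond}, $\PP(E_s\mid\cF_s)\ge R^{-o(1)}\Es(a)$, again up to a negligible error. A given $s$ is obtained from at most $CL^k$ points $a$. Summing over $a$ proves the lemma.
\end{proof}

\begin{cor}\label{cor:switches}
Let $R=4n$, and let $\tau$ be the first time at which $\bar Y$ has visited $n$ points. With $Q$-probability at least $1/n$, we have $\tau\le3T$ and $Y[0,\tau]$ has at least $n^{3/4}$ switches.
\end{cor}

\begin{proof}
Take $K=\emptyset$, and let $I$ be the number of $s\le\min(\tau,T)$ for which $E_s$ occurs. By \eqref{eq:reach}, $Q(\tau\le T)\ge cn^{-1/100}$. Lemma~\ref{lem:switch} and Proposition~\ref{prop:cap} therefore give $\EE_QI\ge n^{0.77}$.

Each switch accounts for at most $r+1$ values of $s$, and $Y[0,\tau]$ has at most $n$ switches. So $I\le Crn$, and hence $Q(I\ge n^{0.76})\ge1/n$. On this event $\tau\le\theta\le3T$, and $Y[0,\tau]$ has at least $I/(r+1)-2$ switches.
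\end{proof}

\section{Bridges}\label{sec:bridges}

A \emph{bridge} is a path from the origin whose two ends are marked, and all of whose other cells are strictly higher than the first and strictly lower than the last. Its height is the height of its endpoint. The junction of two bridges is always a cut time. So a concatenation of bridges is a bridge, and $P(\gamma\circ\gamma')=P(\gamma)P(\gamma')$ by Lemma~\ref{lem:cut}. By a random element of a set of paths we mean one chosen with probability proportional to $P$. Put
\[
\kappa:=d/2000.
\]

\begin{prop}\label{prop:bridges}
For every large $t$ there is a set $\mathcal B_t$ of bridges, of a common length at most $t$ and of height at least $t^{1/60}$, with $P(\mathcal B_t)\ge t^{-12}$. The endpoint of a random element of $\mathcal B_t$ takes no value with probability more than $t^{-\kappa}$.
\end{prop}

\subsection{Spreading the endpoint}
In this subsection $n:=t^{1/50}$, $N=R:=4n$ and $T:=R^{40}$. A path is \emph{rising} if its height is minimal at its first cell and maximal at its last cell. It is \emph{falling} if its mirror image in the first coordinate is rising.

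\begin{lem}\label{lem:close}
Let $\mathcal P$ be a set of rising paths from the origin, of length at most $3T$, with endpoints outside $B(0,100L)$. Suppose that $\sum_{\gamma\in\mathcal P}W(\gamma)\ge T^{-2}$. Then there is a set of bridges of a common length at most $4T$ and of $P$-probability at least $T^{-7}$, each ending at $6Le_1$ plus the endpoint of a path in $\mathcal P$.
\end{lem}

\begin{proof}
Translate the paths to start at $v:=3Le_1$, and let $v'$ denote the endpoint. Apart from a negligible weight, $v$ and $v'$ are tame. Stop the path just before its first cell $y$ in $B(v',\rho')$. Start it just after its last earlier cell $z$ in $B(v,\rho)$. Here $\rho,\rho'\in[L,2L)$ are chosen so that $y$ and $z$ are good. Fix $\rho$, $\rho'$, $z-v$, $y-v'$ and the numbers of steps removed at the two ends. This costs a factor $T^{-2}R^{-o(1)}$.

Now apply Lemma~\ref{lem:glue} twice. The first route goes from a marked cell at the origin straight up into $B(v,\rho)$, and then to $z$. The second goes from $y$ through $B(v',\rho')$, and then straight up to a marked cell at $v'+3Le_1$. The results are distinct bridges of total probability at least $T^{-5}$. Keep those of the most likely length.
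\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bridges}]
Take a path $Y[0,\tau]$ as in Corollary~\ref{cor:switches}. Starting from a highest point, go forward to the last lowest point, then to the last highest point after it, and so on. Do the same backwards. This splits the path into rising and falling pieces, and no difference of heights occurs in more than four of them.

Suppose that $J$ pieces contain a switch time. Alternate pieces in this list have disjoint projections, so the height differences of the $J$ pieces sum to at most $2n$. Hence $J\le C\sqrt n$, and some piece has at least $n^{1/5}$ switches. By stationarity, the rising or falling paths from the origin with length at most $3T$ and at least $n^{1/5}$ switches have total weight at least $1/(4nT)$.

Replace the step $v$ of a switch by another allowed step, translating the rest of the path. This does not change the projection. So it preserves the set of switches, and by Lemma~\ref{lem:cut} and (A2) it preserves the weight. Given everything else, the steps $v$ therefore form a simple random walk in $\ZZ^m$ with at least $n^{1/5}$ steps. The paths of any one length have total weight $1$. It follows that our paths with a given endpoint have total weight at most $CTn^{-m/10}$.

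Let $\delta:=4Tn^{-m/20}$ and
\[
\Sigma:=\{x:P(Y_j=x)\ge\delta\text{ for some }j\le4T\},
\]
so that $|\Sigma|\le2n^{m/20}$. Discard a path if its endpoint, or the mirror image of its endpoint, is in $(\Sigma-6Le_1)\cup B(0,100L)$. This removes weight at most $CTn^{-m/20}$. Forget the marks and reflect the falling paths. Lemma~\ref{lem:close} now gives a set of bridges of probability at least $T^{-7}$ that end outside $\Sigma$. For a random element of it, each endpoint has probability at most $\delta T^7\le t^{-\kappa}$.

It remains to add height. By \eqref{eq:reach}, symmetry and stationarity, the rising paths of length at most $T$ that gain height at least $R$ have total weight at least $T^{-2}$. Lemma~\ref{lem:close} turns them into a second set of bridges. Let $\mathcal B_t$ consist of the concatenations of a bridge from each set. Its length is at most $8T\le t$ and its probability is at least $T^{-14}\ge t^{-12}$.
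\end{proof}

\subsection{Chains}
A \emph{chain of scale $t$} is a concatenation of bridges from
\[
\dots,\ \mathcal B_{t^{1/4}},\ \mathcal B_{t^{1/2}},\ \mathcal B_t,
\]
in this order, starting from the smallest of these scales above a large constant. A \emph{reversed chain} uses the opposite order. Both kinds have a fixed length at most $2t$ and total probability at least $t^{-24}$. For both, the endpoint of a random one takes no value with probability more than $t^{-\kappa}$.

\begin{lem}\label{lem:chain}
A chain has at most $Ca^{120}$ cells of height at most $a$, for every $a\ge1$. A random chain visits a given $y\ne0$ with probability at most $C|y|^{-\kappa/3}$.
\end{lem}

\begin{proof}
The first bridge has bounded length. Any other bridge, of scale $s$ say, follows a bridge of scale $\sqrt s$. So it starts at height at least $s^{1/120}$, which gives the first claim. It can visit $y$ only if $2s\ge|y|$. By the spreading of the preceding bridge, it does so with probability at most $(s+1)s^{-\kappa/2}$. Sum over $s$.
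\end{proof}

\subsection{Traveling far}
\begin{lem}\label{lem:far}
Let $K:=\{z\in B(0,t)\subset\ZZ^k:z_1<0\}$ and $R:=t^{d/1000}$. Then
\[
P\big(\theta<\infty,\ \dist(\bar Y[1,\theta],K)\ge2\big)\ge t^{-O(1)}.
\]
\end{lem}

\begin{proof}
Let $\tau\le t^{2400}$ be the length of the bridges in $\mathcal B_{t^{2400}}$. With probability $t^{-O(1)}$, the path $Y[0,\tau]$ is one of them. Its projection then has at least $t^{40}$ points, so the set $A$ of Lemma~\ref{lem:switch} has $\capt_R(A)\ge ct^{31}$. Since $|K|\le Ct^{20}$, that lemma gives $\sum_{s\le\tau}P(E_s\mid\cF_s)\ge1$, outside a negligible event.

Count the times $s\le\tau$ for which $Y[1,s]$ has positive height and $E_s$ occurs. We have shown that their expected number is at least $t^{-O(1)}$. There are at most $\tau$ of them, and any one of them implies the event of the lemma.
\end{proof}

\section{Links}\label{sec:links}

In this section the law is $\PP\in\{Q,P\}$. Fix $N$, and let $\zeta\le\infty$ be the first time at which the tracer has visited $N$ cells. Define two scales by
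\[
b:=N^{200/\kappa},\qquad t:=b^{4000}=N^{O(1/d)}.
\]
They satisfy $b^{-\kappa}=N^{-200}$, $b^dt^{-\kappa}\le N^{-200}$ and $t^{d/1000}\ge N$.

A \emph{pipe} is a straight bridge of length $r^2$. By Lemma~\ref{lem:glue}, pipes have total probability $N^{-o(1)}$. A \emph{lower half} is a reversed chain of scale $t$ followed by a pipe. An \emph{upper half} is a pipe followed by a chain of scale $t$. Both have the same length $\ell\le2t+r^2$.

\begin{definition}
There is a link with midpoint $\mu>\ell$ if $\Lambda^-:=Y[\mu-\ell,\mu]$ is a translated lower half, $\Lambda^+:=Y[\mu,\mu+\ell]$ is a translated upper half, and $\mu-\ell$ is a cut time of $Y[0,\mu+\ell]$.

The link is intact at time $s\ge\mu+\ell$ if $\mu+\ell$ is a cut time of $Y[0,s]$. Its past is $\Gamma:=Y[0,\mu-\ell)$, and its future at time $s$ is $\Phi:=Y[\mu+\ell,s]$. It is separated at time $s$ if
\[
\dist(\Gamma,\Lambda^+\cup\Phi)>10b\qquad\text{and}\qquad\dist(\Lambda^-,\Phi)>10b.
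\]
\end{definition}

The aim of this section is the following theorem.

\begin{thm}\label{thm:links}
There is $\alpha=O(1/d)$ such that, with probability at least $1-N^{-100}$, the following holds. There is a sequence of links, disjoint in time and all intact until $\zeta$, whose end times split $[0,\zeta]$ into intervals in each of which at most $N^\alpha$ new cells are discovered.
\end{thm}

The sequence may be empty if the tracer never visits more than $N^\alpha$ cells.

\subsection{Avoiding the past}
\begin{lem}\label{lem:sep}
With probability at least $1-N^{-150}$, every link that is intact at a time $s\le\zeta$ is separated at that time.
\end{lem}

\begin{proof}
Fix a path $\gamma$ with at most $N$ cells. Continue it by three independent paths: a random lower half, a random upper half, and a $P$-trajectory stopped at its $N$th cell. Condition on all but the first. Then $\Lambda^+\cup\Phi$ is a fixed set translated by the endpoint of the lower half. In the same way, the position of $\Phi$ relative to $\Lambda^-$ is randomized by the endpoint of the upper half. Hence
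\begin{equation}\label{eq:sep}
\text{separation fails with probability at most }CN^2b^dt^{-\kappa}\le CN^{-198}.
\end{equation}

The start, midpoint and end of an intact link are cut times. By Lemma~\ref{lem:cut}, the probability that a link starts at the end of $\gamma$ and violates the lemma is at most $CN^{-198}\PP(\gamma)$. The last cell of such a $\gamma$ is a new cell, so the sum of $\PP(\gamma)$ over these paths is at most $N$.
\end{proof}

\subsection{Departures}
Let $\zeta_s\ge\zeta$ be the first time at which $Y[s,\cdot\,]$ has $N$ cells. We say that there is a \emph{departure} at time $s\ge1$ if:
\begin{itemize}
\item[(D1)] each cell of $Y[s,\zeta_s]$ is within distance $3$ of $Y_s$, or at distance at least $2$ from $Y[0,s)$;
\item[(D2)] some link ends at a time $s'\in(s,s+10t)$ and is intact until $\zeta_s$, and $Y[s+10t,\zeta_s]$ is at distance more than $10$ from $Y[0,s')$ and more than $10b$ from $Y[0,s)$.
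\end{itemize}
Let $q_s$ be the probability of a departure at time $s$, conditioned on $\cF_s$.

A cell $x$ is \emph{free} for a set $O$ if a random chain of scale $b$ started at $x$ stays at distance more than $10L$ from $O$ with probability at least $\frac12$. The next lemma says that the tracer cannot reach a free cell without having had a chance to depart. Part (b) covers a tracer that comes close to an old pipe.

\begin{lem}\label{lem:depart}
There is an event $\Omega$ with negligible complement on which the following holds for all finite times $1\le S\le\tau\le\zeta$, with $O:=Y[0,S)$.
\begin{itemize}
\item[(a)] $\sum_{s=S}^\tau q_s\ge t^{-O(1)}\,\#\{x\in Y[S,\tau]:x\text{ is free for }O\}$.
\item[(b)] Suppose that $O\cap B(w_0,3r)$ is the axis of this box parallel to $e_1$, that $Y_{S-1}\notin B(w_0,3r)$, that $Y_\tau\in B(w_0,r)$, and that $w_0+re_2$ is free for $O$. Suppose also that for each $\rho\in[2r,3r]$, the first cell of $Y[S,\tau]$ in $B(w_0,\rho)$ is not on the axis. Then $\sum_{s=S}^\tau q_s\ge t^{-O(1)}$.
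\end{itemize}
\end{lem}

\begin{proof}
Let $\Omega$ be the event that all of $B(0,N)$ is tame. Fix a realization in $\Omega$, and put $A:=Y[0,\tau]$.

A \emph{test path} is a concatenation of five parts: a chain of scale $b$, a lower half, an upper half, a pipe and a tail. The tail is a path from the event of Lemma~\ref{lem:far}, with $10t$ in place of $t$, stopped at its $N$th cell. The first four parts form a bridge of length less than $5t$, so all junctions are cut times. Hence test paths have total probability $t^{-O(1)}$, and the five parts of a random test path are independent.

Start a random test path at a cell $x$ that is free for $O$. Call it \emph{acceptable} if its first part is at distance more than $10L$ from $O$, the rest is at distance more than $10r$ from $A$, and the tail is at distance more than $10b$ from $A$. These three conditions fail with probabilities at most $\frac12$, $CN^2r^db^{-\kappa}$ and $CN^2b^dt^{-\kappa}$. So the trajectories that follow an acceptable test path from $x$ have $W$-measure $t^{-O(1)}$. Discarding a negligible measure, we may assume that all of $B(x,3b)$ is tame in their environment.

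We prove (a). Since $x\in A$, there is a last time at which the test path is within distance $10$ of some $w\in A$. This time lies in the first part, so $B(w,2L)$ is disjoint from $O$. By tameness of $w$ in both environments, there is $\rho\in[L,2L)$ for which two cells are good: the first cell $Y_s$ of the tracer in $B(w,\rho)$, and the last cell $z$ of the test path in $B(w,\rho)$. We have $s\in[S,\tau]$, and $z$ belongs to the first part. Let $\eta$ be the rest of the test path after $z$. It avoids the box and is at distance more than $10$ from $A$.

Join $Y[0,s)$ to $\eta$ by a route in the box. The glued path has a departure at time $s$. Indeed, (D1) follows from property (2) of routes. For (D2), note that the last four parts of the test path are far from the past and from the route. So the two halves form a link that stays intact. The tail is at distance more than $10$ from the first three parts, since it avoids the half-box of Lemma~\ref{lem:far} and these parts lie below the final pipe.

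Shift each test trajectory in time so that the visit to $z$ is at time $0$. The shift is at most $2b$. So each shifted trajectory is obtained at most $2b+1$ times, even as $x$ varies. It follows that
\[
\sum_{w,\rho,z}\ \sum_\eta W(z\eta;\ z\text{ is good})\ge t^{-O(1)}\,\#\{x\in Y[S,\tau]:x\text{ is free for }O\}.
\]
In the inner sum we keep only paths $\eta$ that do not extend another one, so that they describe disjoint events. By \eqref{eq:cond}, each inner sum is at most $N^{o(1)}q_s$. A given $s$ arises from $N^{o(1)}$ triples $(w,\rho,z)$. This proves (a).

For (b), start the test paths at $x=w_0+re_2$. Those that come within distance $10$ of $A$ are treated as above. For the others use the boxes $B(w_0,\rho)$ with $\rho\in[2r,2r+L)$, and let $s$ be the first time from $S$ on at which the tracer is in the box. Then $Y[0,s)$ meets the box only in its axis, and $Y_s$ is a boundary cell off the axis. So a route exists, and the rest of the argument is the same.
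\end{proof}

\subsection{Creating links}
Let $h(s)$ be the number of links that are intact at time $s$ and whose end time $s'$ satisfies $\dist(Y_s,Y[0,s'))>10$. This number is $\cF_s$-measurable.

\begin{lem}\label{lem:create}
There is $n_1=t^{O(1)}$ such that, for every $J\le N/n_1$, the probability that the tracer visits $Jn_1$ cells before $h$ reaches $J$ is negligible.
\end{lem}

\begin{proof}
Let $\tau$ be the first time at which one of the two things happens. Suppose that there is a departure at $s$. By (D1), the links counted by $h(s)$ stay intact until $\zeta$. By (D2), they and one new link are counted at all times in $[s+10t,\zeta]$. Hence at most $10t$ departures up to time $\zeta$ occur at any given value of $h$. So there are at most $11tJ$ departures up to time $\tau$.

Consequently, given the past at any stopping time, the expected remaining part of $\sum_{s\le\tau}q_s$ is at most $11tJ$. Iterating Markov's inequality, as in Khasminskii's lemma, we get
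\[
\PP\Big(\sum_{s\le\tau}q_s\ge23tJ\,i\Big)\le2^{-i}.
\]
Take $i=\log^2N$. By Lemma~\ref{lem:chain}, every cell outside $B(0,r)$ is free for $\{Y_0\}$. So if $Jn_1$ cells were visited by time $\tau$, Lemma~\ref{lem:depart}(a) would give $\sum_{s\le\tau}q_s\ge t^{-O(1)}(Jn_1-Cr^d)$ on $\Omega$. This exceeds $23tJ\log^2N$ when $n_1$ is a sufficiently large absolute power of $t$.
\end{proof}

\subsection{No long retreats}
\begin{lem}\label{lem:retreat}
Let $S$ be a stopping time. Suppose that $S\le\zeta$ is finite, and that we are given a link, chosen $\cF_S$-measurably, which is intact and separated at time $S-1$. Let $\mathcal R$ be the event that the tracer comes within distance $1$ of the past $\Gamma$ of this link during $[S,\zeta]$. Then
\[
\PP(\mathcal R^c\mid\cF_S)\ge t^{-O(1)}\,\PP(\mathcal R\cap\Omega\mid\cF_S).
\]
\end{lem}

\begin{proof}
Let $w_0$ be the middle cell of the link, and measure heights from $w_0$. Write
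\[
O=Y[0,S)=\Gamma\cup\Lambda^-\cup\Lambda^+\cup\Phi.
\]
We claim that a cell $x$ with $|x-w_0|\ge r$ is free for $O$ if it satisfies all of the following:
\begin{enumerate}
\item $\dist(x,\Gamma\cup\Phi)>3b$;
\item $\dist(x,\Lambda^+)>3b$, or $x$ has height at most $0$;
\item $\dist(x,\Lambda^-)>3b$, or $x$ has height at least $0$.
\end{enumerate}
A chain of scale $b$ has length at most $2b$, so we may ignore sets at distance more than $3b$. Suppose that $x$ has height at most $0$. Then the pipe of $\Lambda^+$ is at distance at least $r$ from $x$, and a cell of $\Lambda^+$ of height $a$ is at distance at least $a$. By both parts of Lemma~\ref{lem:chain}, the chain from $x$ comes within $10L$ of $\Lambda^+$ with probability at most
\[
CL^d\Big(r^{2-\kappa/3}+\sum_{a\ge r^2}a^{120-\kappa/3}\Big)=o(1).
\]
The bound for $\Lambda^-$ is the same, and the claim follows. In particular, by separation, $w_0+re_2$ is free.

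Let $\Xi$ consist of the cells within distance $3b$ of $\Phi$, together with the cells of positive height within distance $3b$ of $\Lambda^+$. We have $Y_{S-1}\in\Xi$ and $\dist(\Xi,\Gamma)>7b$. Let $\tau\ge S$ be the exit time from $\Xi$. On $\mathcal R$ it is finite and at most $\zeta$.

The cell $x=Y_\tau$ is outside $\Xi$ and adjacent to it, so it satisfies (1) and (2). It also satisfies (3): either $Y_{\tau-1}$ has positive height, or it is within $3b$ of $\Phi$ and thus far from $\Lambda^-$. If $|x-w_0|\ge r$, we can therefore apply Lemma~\ref{lem:depart}(a).

If $|x-w_0|<r$, we apply part (b). Its last hypothesis holds for the following reason. To enter $B(w_0,\rho)$ on the axis, the tracer must come along the axis. It cannot come from above, because the flux in the pipes points upwards. It cannot come from below, because those cells are not in $\Xi$. In both cases, then,
\[
\sum_{s=S}^\tau q_s\ge t^{-O(1)}\qquad\text{on }\mathcal R\cap\Omega.
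\]

On the other hand, a departure at a time $s\in[S,\tau]$ rules out $\mathcal R$ by (D1), and forces $\tau\le s+10t$ by (D2). So the number of departures in $[S,\tau]$ is at most $11t\,\mathbf 1_{\mathcal R^c}$. Taking conditional expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Let $\varepsilon=t^{-O(1)}$ be the factor in Lemma~\ref{lem:retreat}. Put $J':=t/\varepsilon$ and $J:=(2\ell+1)J'$, and define $\alpha$ by $N^\alpha=Jn_1$. Then $\alpha=O(1/d)$.

Let $S_1$ be the first time at which $h\ge J$. Among the links counted then, choose $J'$ that are disjoint in time, and number them from the latest to the earliest. Let $S_{i+1}$ be the first time from $S_i$ on at which the tracer is within distance $1$ of the past of the $i$th link. The links numbered $i,\dots,J'$ are intact until time $S_i-1$.

Let $a_i$ be the probability that $S_i\le\zeta$ is finite and that, for all $j\le i$, the $j$th link is separated at time $S_j-1$. Lemma~\ref{lem:retreat} gives
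\[
a_{i+1}\le\frac{a_i}{1+\varepsilon}+\PP(\Omega^c),
\]
so $a_{J'}$ is negligible. Combine this with Lemmas~\ref{lem:sep} and~\ref{lem:create}. We find that with probability at least $1-2N^{-150}$:
\begin{itemize}
\item[$(*)$] if the tracer visits $N^\alpha$ cells, then by that time it has completed a link that stays intact until $\zeta$.
\end{itemize}

Finally, we apply $(*)$ after each link. Under $P$, a failure of $(*)$ is witnessed by a finite path. Let $\gamma$ be a path that ends with a link. By Lemma~\ref{lem:cut}, the probability that $\gamma$ is followed by such a witness while its link is intact is at most $2N^{-150}\PP(\gamma)$. As before, the sum of $\PP(\gamma)$ over these paths is at most $N$. Moreover, while the link is intact, a link of the continuation is also a link of the whole trajectory. The required sequence can therefore be constructed one link at a time.
\end{proof}

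\section{Concatenation}\label{sec:concat}

From now on $d$ is so large that $\alpha\le1/1000$. We write $\zeta(N)$ for $\zeta$. Let $\mathcal I$ be the event that $Y[0,\infty)$ is an infinite set.

\begin{lem}\label{lem:infinite}
We have $Q(n\le|Y[0,\infty)|<\infty)\le Cn^{-100}$ and $Q(\mathcal I)>0$. Almost surely on $\mathcal I$, every cell is visited finitely often.
\end{lem}

\begin{proof}
On $\mathcal I^c$ only finitely many positive times are last visits to a cell. By Poincar\'e recurrence there are then none, and the tracer returns to $Y_0$ infinitely often. This is impossible if a link stays intact forever. So Theorem~\ref{thm:links} gives
\[
Q(N^\alpha<|Y[0,\infty)|<N)\le N^{-100}.
\]
Summing over $N=n,n^2,n^4,\dots$ proves the first claim. Comparing it with \eqref{eq:reach} proves the second.

Theorem~\ref{thm:links} with $N=2^j$ and the Borel--Cantelli lemma show that on $\mathcal I$ the cell $Y_0$ is visited finitely often. By stationarity the same holds for every $Y_s$.
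\end{proof}

Let $Q':=Q(\,\cdot\mid\mathcal I)$.

\begin{lem}\label{lem:renew}
For every $N$ there is a law $P_N$ on paths with $N$ cells such that the following holds under $Q'$. For each stopping time $S\le\zeta(N)$ there are a time $\mu\ge S$ and a $P_N$-path independent of $\cF_S$ such that, with probability at least $1-N^{-90}$, at most $N^{4\alpha}$ cells are discovered between $S$ and $\mu$, and from $\mu$ on the tracer follows a translate of this path. Here paths include the real time spent in each cell after the first.
\end{lem}

\begin{proof}
We use the links of scale $3N$. To avoid overlaps, toss an independent coin at each time, with heads probability $1/\ell$. Call a time \emph{selected} if it shows heads and the previous $2\ell$ times do not.

A selected time $\mu$ is a \emph{candidate} if:
\begin{enumerate}
\item $Y[\mu-\ell,\mu]$ is a lower half, and $\mu-\ell>S$ is a cut time of $Y[0,\mu]$;
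\item at most $N^{4\alpha}$ cells were discovered between $S$ and $\mu$;
\item no link that starts after $S$ and has a selected midpoint is intact at time $\mu$.
\end{enumerate}
Let $\mathcal G$ be the set of paths, stopped at their $N$th cell, that begin with an upper half whose end is a cut time. A candidate $\mu$ is \emph{final} if the continuation from $\mu$ is in $\mathcal G$, and $\mu$ remains a cut time until the end of this continuation. There is at most one final candidate, since its link violates (3) at all later selected times satisfying (2).

We next check that one exists. Suppose that $\mathcal I$ and the event of Theorem~\ref{thm:links} hold. At least $N^{2\alpha}$ of the links given by the theorem start after $S$ and have midpoints satisfying (2). These midpoints are selected independently, each with probability at least $c/\ell\ge cN^{-\alpha}$. So, apart from a negligible probability, one of them is selected.

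Now take the first selected midpoint $\mu$ of a link that starts after $S$ and is intact until $Y[\mu,\cdot\,]$ has $N$ cells. An earlier link that is intact at time $\mu$ stays intact as long as $\mu$ is a cut time. By minimality, $\mu$ therefore satisfies (3), and it is final. Conversely, a final candidate forces the tracer to visit $N$ cells. By Lemma~\ref{lem:infinite}, the existence of a final candidate and the event $\mathcal I$ differ by probability at most $CN^{-100}$.

By Lemma~\ref{lem:cut}, the joint weight of the path up to the final candidate and its continuation $\eta\in\mathcal G$ is the weight of the former times $P(\eta)$, restricted to pairs whose junction is a cut time. By \eqref{eq:sep}, summed as in the proof of Lemma~\ref{lem:sep}, removing this restriction changes the measure by at most $N^{-150}$. The unrestricted measure is a product. So the lemma holds with $P_N:=P(\,\cdot\mid\mathcal G)$.
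\end{proof}

Let $Z_0,Z_1,\dots$ be the distinct cells of the tracer in order of discovery, and put $\beta:=1/100$.

\begin{cor}\label{cor:concat}
Let $S\le\zeta(N)$ be a stopping time at which a new cell $Z_n$ is entered. Under $Q'$ there is a copy $Z'$ of $Z$, independent of $\cF_S$, such that with probability at least $1-N^{-80}$,
\[
\max_{j<N}|Z_{n+j}-Z_n-Z'_j|\le N^\beta.
\]
With the same probability, until time $\zeta(N)$ the tracer is always within distance $N^\beta$ of the most recently discovered cell.
\end{cor}

\begin{proof}
On the event of Theorem~\ref{thm:links} at scale $3N$, the part of the path between two consecutive end times has at most $CN^\alpha$ cells, since these are cut times. This gives the second claim. It also shows that shifting the index of $Z$ by at most $N^{4\alpha}$ changes its value by at most $CN^{4\alpha}$.

While $\mu$ is a cut time, the cells visited after it were not visited before it. So Lemma~\ref{lem:renew} shows that $(Z_{n+j}-Z_n)_j$ is within $CN^{4\alpha}$ of the sequence of distinct cells of an independent $P_N$-path. The same lemma with $S=1$ shows this for $Z$ itself. Combine the two couplings.
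\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:proof}

We first treat $Z$ under $Q'$. By (A2), $Z_n$ is symmetric and its covariance is a multiple of the identity. Let $p\ge2$. Iterating Corollary~\ref{cor:concat}, we can couple $Z[0,pn]$ with a concatenation of $p$ independent copies of $Z[0,n]$ so that
\begin{equation}\label{eq:blocks}
\text{their uniform distance has $L^4$ norm at most }Cp(pn)^\beta.
\end{equation}
On the exceptional event we used $|Z_j|\le j$.

Let $Z_n^*:=\max_{j\le n}|Z_j|$. By \eqref{eq:blocks} and Doob's inequality,
\[
\|Z^*_{pn}\|_4\le C\sqrt p\,\|Z_n^*\|_4+Cp(pn)^\beta.
\]
Iterating with a large fixed $p$ gives $\|Z^*_n\|_4\le Cn^{0.51}$.

Let $s_n:=\|Z_n\cdot e_1\|_2$. The case $p=2$ of \eqref{eq:blocks} gives $|s_{2n}-\sqrt2s_n|\le Cn^\beta$. So there is $\sigma_0\ge0$ such that
\begin{equation}\label{eq:var}
s_n=\sigma_0\sqrt n+O(n^\beta)\qquad\text{when $n$ is a power of }2.
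\end{equation}

To see that $\sigma_0>0$, let $R:=n^{1/40}$. By \eqref{eq:reach}, symmetry and Lemma~\ref{lem:infinite}, with $Q'$-probability at least $cR^{-1/100}$ the height exceeds $R$ within $n$ steps. Apply Corollary~\ref{cor:concat}, with $N=4n$, at the first time this happens or at $\zeta(N)$ if that is earlier. Since $Z'$ is symmetric and $n^\beta=o(R)$, we get $Q'(Z_{2n}\cdot e_1\ge R/2)\ge cR^{-1/100}$. Thus $s_{2n}\ge n^{1/50}$, and \eqref{eq:var} forces $\sigma_0>0$.

For large $N$, apply \eqref{eq:blocks} with $n$ a power of $2$ of order $N^{0.9}$ and $p$ of order $N^{0.1}$. The error is $o(\sqrt N)$, and $p\|Z_n^*\|_4^4=o(N^2)$. Donsker's theorem for triangular arrays now gives
\begin{equation}\label{eq:donsker}
\big\{Z_{\lfloor sN\rfloor}/\sqrt N\big\}_{s\ge0}\to\{\sigma_0B(s)\}_{s\ge0}.
\end{equation}
By Corollary~\ref{cor:concat}, the limit is independent of the motion in the first cell.

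We now return to real time. Under $Q$ the durations of the passages are stationary and positive. They are integrable because a cell has finite volume. In particular the motion is defined for all times. Let $\nu(t)$ be the number of cells discovered by real time $t$. By the ergodic theorems of Birkhoff and Kingman, $\nu(t)/t$ converges almost surely to a finite limit $\varrho$. On $\mathcal I$ some time is a last visit to a cell, by Lemma~\ref{lem:infinite}. By stationarity, last visits then have positive frequency, so $\varrho>0$.

The limit $\varrho$ is constant under $Q'$. Indeed, apply Lemma~\ref{lem:renew} with $S=\zeta(\sqrt N)$. Consider the rate of discovery before $S$, and the rate of discovery along the $N$ cells after $\mu$. Both converge to $\varrho$ in probability, and they are asymptotically independent. So $\varrho$ is independent of itself.

By \eqref{eq:donsker} and the second part of Corollary~\ref{cor:concat}, the invariance principle holds under $Q'$ with $\sigma:=\sigma_0\sqrt\varrho$.

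Finally, let $X(0)$ be uniform in the cell $0$. By Poincar\'e recurrence, almost every point whose streamline leaves this cell has also entered it. On this event, the law of the environment and the last entry point is proportional to $Q$ weighted by the duration of the passage through $Y_0$. This weight is positive and integrable, and it depends only on the motion in the first cell. Hence $X$ is unbounded with positive probability, and conditioned on this event it has the same scaling limit as under $Q'$. It tends to infinity by Lemma~\ref{lem:infinite}.\qed

\appendix
\section{A Gaussian example}\label{app}

\begin{prop}
For every $d\ge3$ there is an admissible field that is centered Gaussian.
\end{prop}

Smoothness, finite range of dependence and lattice invariance hold for all admissible fields, by the definition.

\begin{proof}
Divide the cell into $5^d$ subcubes, indexed by the grid $\{-2,\dots,2\}^d$. We first define fluxes on this grid. For each unit vector $n$, send the flux $f_n$ from the center through $n$ and $2n$ and out of the cell. To this add the curl of independent standard Gaussians on the plaquettes of the grid. These Gaussians are the variable $\omega$.

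Next we interpolate. Let $\chi:[0,1]\to[0,1]$ be smooth and equal to $0$ near $0$. Assume that $\chi(1-x)=1-\chi(x)$ and that $\chi'>0$ wherever $0<\chi<1$. Rescale a subcube to $[0,1]^d$, and let $a_i$ and $a_i+\beta_i$ be the fluxes in direction $e_i$ through its faces $x_i=0$ and $x_i=1$. Then $\sum_i\beta_i=0$. Set
\[
U_i(x):=\big(a_i+\beta_i\chi(x_i)\big)\prod_{j\ne i}\chi'(x_j).
\]
This field is divergence-free, and the fields of adjacent subcubes fit together smoothly. So (A1) and (A2) hold. The field is linear in $(f,\omega)$, so $u$ is centered Gaussian. In the coordinates $y_i=\chi(x_i)$ the flux measure on each face is uniform, and up to a time change the motion is
\begin{equation}\label{eq:linear}
\dot y_i=a_i+\beta_iy_i.
\end{equation}

To prove (A3), we steer the tracer through the subcubes $2n,n,0,n',2n'$. The rest of the grid is connected, and plaquettes generate all circulations on the grid. So the fluxes on the grid edges at these five subcubes form a Gaussian vector that is non-degenerate, subject to conservation at each of them. Its mean is $O(M)$ and its covariance does not depend on $f$. Its density is therefore at least $e^{-CM^2}$ at all values of size $O(M)$.

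Require the grid edges at $2n$ other than $(2n,n)$ to carry inflows in $[1,2]$. Then the tracer must pass to the subcube $n$. Require the grid edges at $0$, $n'$ and $2n'$ that are not on the chosen path to carry outflows in $[1,2]$. Then all fluid leaving the cell through the face $n'$ comes from the face between $n$ and $0$. The fluxes into and out of the subcube $n$ along the path are now in $[1,CM]$.

In this subcube, require the transversal $\beta_i$ to be $O(M)$, and condition on all the fluxes considered except the transversal $a_i$. Under \eqref{eq:linear}, the time $\tau$ needed to cross the subcube is in $[c/M,1]$. At that time the transversal coordinates are
\[
y_i'=y_i+\vartheta_i(a_i+\beta_iy_i),\qquad\vartheta_i:=\int_0^\tau e^{\beta_is}\,ds\in[c/M,e^{CM}].
\]
Each coordinate is monotone in time. So the tracer crosses the subcube whenever $y'\in(0,1)^{d-1}$. Every such $y'$ is attained with $a_i=O(M)$, and hence $y'$ has density at least $e^{-CM^2}$ on $(0,1)^{d-1}$.

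The last three subcubes preserve the flux measure. So the exit point has law at least $e^{-CM^2}f_{n'}\,g$ on the face $n'$. Since $f_{n'}\ge e^{-M^2}$, this is (A3).
\end{proof}

\end{document}
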